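\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}\newcommand{\ve}{\varepsilon}
\newcommand{\fS}{\mathfrak S}\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}\newcommand{\cA}{\mathcal A}

\begin{document}
\title[Lattice points on determinant hypersurfaces]{Lattice points on determinant hypersurfaces: boxes and arbitrary norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge3$ we count the $n\times n$ integer matrices of determinant $r\ne0$ in any box inside $[-X,X]^{n^2}$, with error term $O(X^{n^2-n-1+\ve})$, uniformly in $r$ and in the box. The exponent is best possible. For the balls of an arbitrary norm we obtain a saving $\delta_n\ge (n-1)/(2n-1)$ in the exponent, with $\delta_n\to1$ as $n\to\infty$. The saving previously available in both problems was $1/(2n)$.
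\end{abstract}
\maketitle

\section{Introduction}

Gauss's argument for the circle shows that the number of integer points in a convex body dilated by $X$ equals its volume up to a relative error $O(1/X)$. The cube shows that no more can be said in general. One would like to know whether the same principle holds on the hypersurface $\det A=r$ in the space of $n\times n$ matrices. Here the integer points are sparse: about $X^{d}$ of them have size at most $X$, where throughout
\[ d=n^2-n . \]
We say that an asymptotic formula for their number has \emph{saving} $\delta$ if its error term is $O(X^{d-\delta+\ve})$.

For the Euclidean norm the problem belongs to the spectral theory of automorphic forms. Selberg obtained the saving $2/3$ for $n=2$. For general $n$, Duke, Rudnick and Sarnak \cite{DRS} saved $1/(n+1)$, and Gorodnik, Nevo and Yehoshua \cite{GNY} roughly doubled this. Blomer and Lutsko \cite{BL} reached $1$ for $n=3$ and $1+1/\sqrt2+O(1/n)$ for large $n$; see \cite{CDK} for generic centres. These results need a norm that is invariant under rotations. For other norms there is an asymptotic formula due to Maucourant \cite{Ma}. The best saving known to us when $n\ge3$, even for the supremum norm, is $1/(2n)$. It comes from the work of Gorodnik and Nevo \cite{GN}; see the statement in \cite[\S2.1]{Ho}.

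For $n=2$ the supremum norm has recently received much attention. Ganguly and Guria \cite{GG} used the Kuznetsov formula to prove the error term $O(|r|^{\theta}X^{3/2+\ve})$ for $r\ll X^{1/3}$, where $\theta$ is an exponent towards the Ramanujan conjecture; see also \cite{Af}. Dhanda, Haynes and Prasala \cite{DHP} and Chapman and Mudgal \cite{CM1} then obtained the optimal saving $1$ for $r\ll X$, by a symmetry of the $2\times2$ equation. Chapman and Mudgal \cite{CM2} also proved the saving $1/2$ uniformly in $r$.

We prove the optimal result in every dimension $n\ge3$, for all boxes and all $r\ne0$. Let $\mu_r=\delta(\det A-r)\,dA$ be the natural measure on the real hypersurface; it is made explicit in \eqref{chart}. Let
\[ a_n(m)=\sum_{d_1\cdots d_n=m}d_2d_3^2\cdots d_n^{n-1},\qquad
\fS_n(r)=\frac{a_n(|r|)}{\zeta(2)\cdots\zeta(n)\,|r|^{n-1}} . \]
Thus $a_n(m)$ is the number of sublattices of index $m$ in $\Z^n$.

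\begin{theorem}\label{main}
Let $n\ge3$ and $X\ge2$. For every integer $r\ne0$ and every product of intervals $\cB\subset[-X,X]^{n^2}$,
\[ \#\{A\in M_n(\Z)\cap\cB:\det A=r\}=\fS_n(r)\,\mu_r(\cB)+O_{n,\ve}\big(X^{d-1+\ve}\big). \]
\end{theorem}

\begin{corollary}\label{cube}
Let $n\ge3$. Uniformly for $0<|r|\le X^{n-1}$,
\[ \#\{A\in M_n(\Z):\det A=r,\ \max|a_{ij}|\le X\}=\fS_n(r)\,\mu_0\big([-1,1]^{n^2}\big)X^{d}+O_{n,\ve}\big(X^{d-1+\ve}\big). \]
For no fixed $r\neq 0$ is the error term $o(X^{d-1})$.
\end{corollary}

Our second theorem shows that for large $n$ the choice of norm costs almost nothing.

\begin{theorem}\label{norms}
There is an absolute constant $C$ with the following property. Let $n\ge3$, let $r\ne0$ be a fixed integer, and let $\|\cdot\|$ be any norm on $M_n(\R)$. Then
\[ \#\{A\in M_n(\Z):\det A=r,\ \|A\|\le X\}=\fS_n(r)\,\mu_0\big(\{\|A\|\le1\}\big)X^{d}+O\big(X^{d-\delta_n+\ve}\big), \]
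where
\[ \delta_n=\max\Big\{\frac{n-1}{2n-1},\ 1-\frac{C}{n^{1/3}}\Big\}. \]
The implied constant depends on $n$, $r$, $\ve$ and the norm.
\end{theorem}

\begin{remark}
By Corollary \ref{cube}, no saving greater than $1$ holds for all norms. So the best saving valid for all norms tends to $1$ as $n\to\infty$. We do not prove that it equals $1$ for any $n$. For the Euclidean norm itself, \cite{BL} is stronger than Theorem \ref{norms}.
\end{remark}

\subsection{Sketch of the proofs}
No automorphic forms are used. Fix an $(n-1)\times(n-1)$ block $B$ of $A$. The determinant equation becomes a bilinear congruence modulo $\det B$ in the remaining row and column. Its Fourier coefficients are classical Kloosterman sums, so Weil's bound saves $X^{(n-1)/2}$. Reduction modulo a corner minor goes back, for $n=3$, to Linnik and Skubenko \cite{LS} and Ustinov \cite{Us}.

The obstacle is the corner entry. It is a quadratic function of the other variables, and a sharp cut-off on it destroys most of the saving. We decompose the cut-offs in the last row dyadically. For each combination of scales we eliminate the entry whose weight is smoothest relative to its cofactor, much as one forms a paraproduct \cite{Bo}. The block $B$, and with it the modulus, then changes from piece to piece, and the cut-offs cost only logarithms. For $n=2$ the closest argument is that of \cite{CM2}, where the modulus depends on which side of the box is met.

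For general norms and large $n$ we fix all but $l\asymp n^{1/3}$ rows. The equation becomes $WU^T\in SL_l(\Z)$, where $W$ consists of the free rows and $U$ spans the lattice orthogonal to the fixed rows. Such fibrations were used by Schmidt \cite{Sc} and Katznelson \cite{Ka}. For most $U$, the map $W\mapsto WU^T$ spreads even very small cubes evenly. We prove this by a second moment estimate in the spirit of the leftover hash lemma \cite{ILL}, which requires only upper bounds. What remains is a smooth count in $SL_l(\Z)$ at height about $X^{n/l}$, and Theorem \ref{main} evaluates it.

\subsection{Notations and conventions}
For a vector or matrix $x$, $|x|$ is the largest absolute value of an entry, and $\langle x\rangle$ is the largest distance of an entry from $\Z$. A dot denotes the entrywise inner product. We put $e(t)=e^{2\pi it}$ and $\widehat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$. The value of $\ve>0$ may change from line to line, and implied constants may depend on $n$ and $\ve$. We assume $0<|r|\ll X^n$, since otherwise there is nothing to count. In particular $\tau(|r|)\ll X^\ve$.

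When $n=k+l$ we write $A=(V;W)$, where $V$ consists of the first $k$ rows. Then $P(V)$ is the largest absolute value of a $k\times k$ minor of $V$. For integral $V$, $g(V)$ is the greatest common divisor of these minors, and $V$ is \emph{primitive} if $g(V)=1$.

\section{Preliminaries}

\subsection{Results from the geometry of numbers}
We use the following standard facts \cite{Ca,Sc}. If $V\in\Z^{k\times n}$ has rank $k$, its columns generate a sublattice of index $g(V)$ in $\Z^k$. Its rows generate a sublattice of index $g(V)$ in the lattice $\Lambda$ of integer points of the row space, and $\Lambda$ has covolume $\Delta\asymp P(V)/g(V)$. The integer vectors orthogonal to $\Lambda$ form a lattice of covolume $\Delta$. The projection of $\Z^n$ orthogonal to $\Lambda$ has covolume $1/\Delta$. Every lattice has a \emph{reduced} basis, that is, one whose lengths have product comparable to the covolume. Finally, $a_k(m)\ll m^{k-1+\ve}$.

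\begin{lemma}\label{bases}
Let $\Lambda$ be a Euclidean lattice of rank $k$ and covolume $\Delta$, and put $R=X^k/\Delta$. Then
\[ \sum_{b_1,\dots,b_k}\frac{X^k}{|\det(b_1,\dots,b_k)|}\ll R^{k+\ve}, \]
where the sum is over linearly independent $b_i\in\Lambda$ of length at most $X$. In particular, $\Lambda$ has $O(R^{k-1+\ve})$ bases consisting of such vectors.
\end{lemma}
\begin{proof}
Assume that the sum is not empty. Then $R\ge1$, and $\Lambda$ has a fundamental domain of diameter $O(X)$. So any ball of radius $O(X)$ contains $O(R)$ lattice points. Fix $b_1,\dots,b_{i-1}$, with span $E$. It suffices to show that $\sum_{b_i}X/\operatorname{dist}(b_i,E)\ll R\log 2R$.

For $t\le X$, let $\cA$ be the set of $b_i$ with $t/2<\operatorname{dist}(b_i,E)\le t$, and suppose $b\in\cA$. For each integer $0\le j\le X/t$, subtract from $5jb$ an integer combination of $b_1,\dots,b_{i-1}$ to obtain a vector $c_j$ of length $O(X)$. The sets $\cA+c_j$ have disjoint projections to $E^\perp$. Hence $\#\cA\cdot X/t\ll R$. In particular $t\gg X/R$, and we sum over dyadic $t$.
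\end{proof}

\begin{lemma}\label{upper}
Let $n=k+l$ with $k,l\ge1$, and let $V$ denote an integer $k\times n$ matrix of rank $k$ with $|V|\le X$.

(a) For every $q\ge1$,
\[ \sum_{V:\ q\mid g(V)}\Big(\frac{X^k}{P(V)}\Big)^{l+1}\ll X^{kn+\ve}q^{-l-1}. \]

(b) Given $V$ and $r\ne0$, there are $O\big(X^{l(n-1)+\ve}g(V)/P(V)\big)$ integer matrices $W$ with $|W|\le X$ and $\det(V;W)=r$.
\end{lemma}
\begin{proof}
(a) Fix the lattice $\Lambda\subset\Z^k$ generated by the columns, of index $g\ll X^k$. Fix also the position of a $k\times k$ block $B$ with $|\det B|=P(V)$. Every other column lies in $\Lambda\cap B[-1,1]^k$, which has at most $3^k|\det B|/g$ elements. By Lemma \ref{bases}, these $V$ contribute
\[ \ll (X^k/g)^l\sum_B X^k/|\det B|\ll (X^k/g)^{n+\ve}. \]
Multiply by $a_k(g)$ and sum over the multiples $g$ of $q$.

(b) Let $\Delta\asymp P(V)/g(V)$ be as above, and project orthogonally to the row space of $V$. The rows of $W$ project to a basis of a sublattice of index $h=|r|/g(V)$ in a lattice of covolume $1/\Delta$. By Lemma \ref{bases} there are $\ll X^\ve h^{l-1}(X^l\Delta/h)^{l-1}$ such bases. Each projected row has $O(X^k/\Delta)$ lifts of length $O(X)$. The total is $O(X^{l(l-1)+kl+\ve}/\Delta)$.
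\end{proof}

\subsection{Results on volumes}
For a real $k\times n$ matrix with $k\le n$, $P(V)$ is comparable to the product of the distances of each row from the span of the preceding ones. These spans have codimension at least $n-k+1$. Integrating one row at a time gives
\begin{equation}\label{gram}
\int_{|V|\le X}\Big(\frac{X^k}{P(V)}\Big)^s dV\ll_s X^{kn}\qquad(0\le s<n-k+1).
\end{equation}

Now take $k=n-1$. Let $B$ be the upper left $k\times k$ block of $A$, and put $m=\det B$. Where $m\ne0$, the hypersurface $\det A=r$ and its measure are given by
\begin{equation}\label{chart}
A=\begin{pmatrix}B&Bz\\ x&x\cdot z+r/m\end{pmatrix},\qquad d\mu_r=dB\,dx\,dz ,\qquad x,z\in\R^k.
\end{equation}
The vector of cofactors of the last row is $u=m(-z,1)$. So $|z|\le1$ means that $P(V)=|m|$. Up to a null set, the hypersurface is the union of $n$ such regions, one for each position of the largest cofactor. They differ by a permutation of the columns, which at most changes the sign of $r$.

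It follows that $\mu_r(\{|A|\le X\})\ll X^{n^2-n}$, for all real $r$ and all $n\ge1$. For general $n=k+l$, resolve the rows of $W$ along and orthogonally to the row space of $V$, and apply this bound in dimension $l$. We obtain
\begin{equation}\label{fibre}
\int_{|W|\le X}\delta(\det(V;W)-r)\,dW\ll X^{(l-1)n}\frac{X^k}{P(V)} .
\end{equation}

\begin{lemma}\label{slab}
Let $n\ge3$ and $k=n-1$. Let $a$ be an entry of $A$, and let $c,r\in\R$ and $\eta>0$.

(a) $\mu_r(\{|A|\le X,\ |a-c|\le\eta\})\ll\eta X^{d-1}$.

(b) If $a$ is in the last row, then $\mu_r(\{|A|\le X,\ P(V)\ge1,\ |a-c|\le\eta X^k/P(V)\})\ll\eta X^{d-1+\ve}$.

(c) For any fixed norm, $\mu_1(\{\|A\|\le X\})=\mu_0(\{\|A\|\le1\})X^d+O(X^{d-1})$.
\end{lemma}
\begin{proof}
By symmetry we may assume in (a) too that $a$ is in the last row. Fix $B$ in \eqref{chart}. The set of $(x,z)$ with $|x|\le X$, $|z|\le1$ and $|a-c|\le\eta$ has measure $O(\eta X^{k-1})$. This is clear if $a=x_i$. For the corner entry it follows from $\int_{|z|\le1}dz/|z|<\infty$, as $k\ge2$. Integration over $B$ gives (a). It also gives (b), because $\int_{|m|\ge1}X^k|m|^{-1}dB\ll X^{k^2+\ve}$ by \eqref{gram}.

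For (c), the part of \eqref{chart} with $|m|<1$ has measure $O(X^{d-k+\ve})$ by \eqref{gram}. Elsewhere the matrices \eqref{chart} for $r=0$ and $r=1$ differ by $O(1)$. Since $\mu_0$ is homogeneous of degree $d$, the claim follows.
\end{proof}

\section{Initial reduction and the main steps of the proof}

Let $c_q(r)$ be the Ramanujan sum. Recall that $|c_q(r)|\le(q,r)$. For $V$ of rank $k=n-l$, put
\[ \rho_r(V)=\sum_{q\mid g(V)}c_q(r)=\begin{cases}g(V)&\text{if } g(V)\mid r,\\0&\text{otherwise.}\end{cases} \]
For a function $f$ on $M_n(\R)$, define
\[ N(f)=\sum_{\substack{A\in M_n(\Z)\\ \det A=r}}f(A),\qquad
M_l(f)=\sum_{\substack{V\in\Z^{k\times n}\\ \operatorname{rank}V=k}}\rho_r(V)\int f(V;W)\,\delta(\det(V;W)-r)\,dW . \]
Both are increasing in $f$.

\begin{proposition}\label{MT}
For $n\ge3$ and every box $\cB\subset[-X,X]^{n^2}$, we have $M_1(1_\cB)=\fS_n(r)\mu_r(\cB)+O(X^{d-1+\ve})$.
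\end{proposition}

Fix a smooth non-decreasing function $\psi$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Let $\cB'\subset[-X,X]^{(n-1)n}$ be a box, and let $a_j\le b_j$ be integers in $[-X,X]$. Writing $v$ for the last row, put
\begin{equation}\label{fdef}
f(V;v)=1_{\cB'}(V)\prod_{j=1}^n\phi_j(v_j),\qquad \phi_j(t)=\psi(t-a_j)-\psi(t-b_j-1).
\end{equation}

\begin{proposition}\label{ET}
For $n\ge3$ and $f$ as in \eqref{fdef}, we have $N(f)-M_1(f)\ll X^{d-1+\ve}$.
\end{proposition}

\subsection{Proof of Theorem \ref{main}}
If a side of $\cB$ contains no integer, the theorem follows from Lemma \ref{slab}(a). Otherwise let $\cB'$ be the factor of $\cB$ belonging to the first $n-1$ rows. Let $a_j$ and $b_j$ be the extreme integers of the $j$-th side in the last row. Then $f=1_\cB$ at integer points. Moreover, $f$ lies between the indicator functions of two boxes whose endpoints are within $1$ of those of $\cB$. Proposition \ref{MT} and Lemma \ref{slab}(a) therefore give $M_1(f)=\fS_n(r)\mu_r(\cB)+O(X^{d-1+\ve})$. Now apply Proposition \ref{ET}. \qed

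\subsection{Proof of Corollary \ref{cube}}
In the coordinates \eqref{chart}, the conditions $|A|\le X$ for determinant $r$ and for determinant $0$ differ only if $x\cdot z$ is within $|r/m|\le X^{n-1}/|m|$ of $\pm X$. By Lemma \ref{slab}(b), and by \eqref{gram} for $|m|<1$, this set has measure $O(X^{d-1+\ve})$. The asymptotic formula follows from Theorem \ref{main}. Between consecutive integer values of $X$ the count is constant, while the main term grows by $\gg X^{d-1}$. This proves the last assertion. \qed

\section{The main term and the proof of Proposition \ref{MT}}

We evaluate $M_l$ for all $l$, since Theorem \ref{norms} needs this. Let $K\subset[-X,X]^{n^2}$ be a convex set, and let $C_1=C_1(n)$ be large. For $q\le X$, let $K_q$ be the set of real $(V;W)$ with $P(V)\ge qX^{k-1}$ for which
\[ \big\{(V';W'):\ |V'-V|\le q,\ |W'-W|\le C_1qX^k/P(V)\big\} \]
meets both $K$ and its complement. Note that $|A|\ll X$ on $K_q$.

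\begin{lemma}\label{compare}
For $k,l\ge1$,
\[ M_l(1_K)=\frac{\mu_r(K)}{\zeta(l+1)\cdots\zeta(n)}\sum_{g\mid r}\frac{a_k(g)}{g^{n-1}}
+O\Big(X^{d-1+\ve}+X^\ve\sum_{q\le X}\frac{(q,r)}{q^2}\mu_r(K_q)\Big). \]
\end{lemma}
\begin{proof}
Let $\pi(q)$ be the proportion of $V$ modulo $q$ whose $k\times k$ minors all vanish. A family of $n$ Haar-random vectors generates $\widehat\Z^k$ with probability $\prod_{i=l+1}^n\zeta(i)^{-1}$. It generates a given subgroup of index $g$ with $g^{-n}$ times this probability, and these probabilities add up to $1$. Therefore
\[ \pi(q)=\prod_{i=l+1}^n\zeta(i)^{-1}\sum_{g:\,q\mid g}\frac{a_k(g)}{g^n}\ll q^{-2+\ve},\qquad
\sum_qc_q(r)\pi(q)=\prod_{i=l+1}^n\zeta(i)^{-1}\sum_{g\mid r}\frac{a_k(g)}{g^{n-1}} . \]

Put $I(V)=\int1_K(V;W)\delta(\det(V;W)-r)\,dW$ if $V$ has rank $k$, and $I(V)=0$ otherwise. We must bound $\sum_q(q,r)|E_q|$, where
\[ E_q=\sum_{V:\,q\mid g(V)}I(V)-\pi(q)\int I(V')\,dV'
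=\sum_{V:\,q\mid g(V)}q^{-kn}\int_{V+[0,q)^{kn}}\big(I(V)-I(V')\big)\,dV' . \]
Matrices with $g(V)=0$ are included here. By \eqref{fibre} and Lemma \ref{upper}(a), $E_q\ll X^{d+\ve}q^{-2+\ve}$. So the terms with $q>X$ contribute $O(X^{d-1+\ve})$.

Let $q\le X$. Only $|V|\le2X$ matters, and then $P(V')=P(V)+O(qX^{k-1})$. First consider the terms with $P(V)\le C_2qX^{k-1}$, where $C_2$ is a large constant. For these, $X^k/P\ll(q/X)^{s-1}(X^k/P)^s$ for $s\geq 1$, both at $V$ and at $V'$. Use \eqref{fibre}, together with Lemma \ref{upper}(a) for $s=2$ and \eqref{gram} for $s=2-\ve$. These terms contribute $O(X^{d-1+\ve}/q)$ to $E_q$, which is acceptable.

In the other terms $P(V')\asymp P(V)$, and the least singular value of $V'$ is $\gg P(V')/X^{k-1}$. Hence $V=V'\gamma$ for a real matrix $\gamma$ with $|\gamma-1|\ll qX^{k-1}/P(V')$. This bound is small if $C_2$ is large. Multiplying $\gamma$ on the left by a dilation along a vector in the kernel of $V'$, we may keep the bound and assume $\det\gamma=1$. The substitution $W=W'\gamma$ gives
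\[ I(V)-I(V')=\int\big(1_K(V;W'\gamma)-1_K(V';W')\big)\,\delta(\det(V';W')-r)\,dW' . \]
The integrand vanishes unless $(V';W')\in K_q$. So these terms contribute at most $\pi(q)\mu_r(K_q)$ to $|E_q|$.
\end{proof}

To prove Proposition \ref{MT}, take $l=1$ and $K=\cB$. The constant is $\fS_n(r)$, because $a_n(|r|)=\sum_{g\mid r}a_{n-1}(g)(|r|/g)^{n-1}$. At a point of $K_q$, either an entry of $V$ is within $q$ of an endpoint of its interval, or an entry of the last row is within $C_1qX^k/P(V)$ of one. Lemma \ref{slab} gives $\mu_r(K_q)\ll qX^{d-1+\ve}$, and the proposition follows. \qed

\section{The error term: reduction to Kloosterman sums}\label{kloos}

In this section and the next two, $k=n-1\ge2$. Write $V=(B\ \ y)$, with $B\in M_k(\Z)$, $m=\det B\ne0$ and $y\in\Z^k$. Put
\[ L_B=B^{-1}\Z^k,\qquad G=L_B/\Z^k,\qquad z=B^{-1}y\in L_B . \]
The group $G$ has order $|m|$. Let $d_1\mid\dots\mid d_k$ be its invariant factors, and set $D(B)=d_1\cdots d_{k-1}$. The \emph{denominator} of $\xi\in\Q^k$ is its order modulo $\Z^k$.

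By \eqref{chart}, the integral last rows with $\det A=r$ correspond to the $x\in\Z^k$ with $x\cdot z+r/m\in\Z$. We detect this condition by additive characters modulo $m$ and apply Poisson summation. For smooth compactly supported $\Psi$ this gives
\begin{equation}\label{poisson}
\sum_{\substack{x\in\Z^k\\ x\cdot z+r/m\in\Z}}\Psi(x)=\frac1{|m|}\sum_{\xi\in L_B}\widehat\Psi(\xi)\,\kappa_\xi(z),
\qquad \kappa_\xi(z)=\sum_{\substack{s\bmod m\\ sz+\xi\in\Z^k}}e\Big(\frac{sr}m\Big).
\end{equation}
The order of $z$ in $G$ is $|m|/g(V)$, so $\kappa_0(z)=\rho_r(V)$. Thus the frequency $\xi=0$ gives exactly the term of $M_1$ belonging to $V$.

For a character $\chi$ of $G$, let $\widehat\kappa_\xi(\chi)=|m|^{-1}\sum_{z\in G}\kappa_\xi(z)\overline\chi(z)$.

\begin{lemma}\label{weil}
If $\xi\in L_B$ has denominator $q$ and $D=D(B)$, then for every $\chi$,
\[ |\widehat\kappa_\xi(\chi)|^2\ll|m|^\ve\,D\,(D,r)\,\frac{(q,r)}q . \]
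\end{lemma}
\begin{proof}
Group the residues $s$ according to $h=(s,m)$, and put $c=|m|/h$. Then $s=hs_0$, where $s_0$ runs over the reduced residues modulo $c$. We take the representatives $s_0$ coprime to $m$. Let $G[h]$ be the $h$-torsion subgroup.

The sum of $\overline\chi(z)$ over the solutions of $sz=-\xi$ in $G$ vanishes unless $\xi=hz_0$ for some $z_0\in G$ and $\chi$ is trivial on $G[h]$. In that case it equals $\#G[h]\cdot\chi(z_0)^{\overline{s_0}}$. Here $\chi(z_0)=e(b/c)$ for some integer $b$, since $cz_0\in G[h]$. Put $J=\#(hG)=|m|/\#G[h]$. The contribution of $h$ is then $S(\pm r,b;c)/J$. By Weil's bound \cite[Corollary 11.12]{IK}, this is at most $\tau(c)c^{1/2}(c,r)^{1/2}/J$ in absolute value.

The group $hG$ has an element of order $d_k/(d_k,h)$, and $c=Dd_k/h$. Hence $c\mid DJ$, and
\[ c\,(c,r)/J^2\le D\,(D,r)\,(J,r)/J . \]
Finally $\xi\in hG$ gives $q\mid J$, so $(J,r)/J\le(q,r)/q$. Sum over $h\mid m$.
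\end{proof}

Frequencies with small denominator give no saving in Lemma \ref{weil}. The next lemma bounds how often a given frequency occurs.

\begin{lemma}\label{average}
If $\xi\in\Q^k$ has denominator $q$, then
\[ \sum_{\substack{|B|\le X,\ \det B\ne0\\ \xi\in L_B}}\frac{D(B)}{|\det B|}\ll X^{k^2-k+\ve}q^{-k}. \]
The sum is empty unless $q\le k!X^k$.
\end{lemma}
\begin{proof}
Fix the isomorphism type of $G$, of order $m\le k!X^k$. We need $q\mid m$. The ring $\operatorname{End}G$ has $\prod_{i,j}(d_i,d_j)\ge mD^2$ elements. Modulo its radical it is a product of matrix algebras over prime fields, whose sizes add up to at most $k$ for each prime. So
\[ \#\operatorname{Aut}G\ge mD^2\prod_{p\mid m}(1-1/p)^k . \]
There are $m^k$ homomorphisms $G\to(\Q/\Z)^k$. Hence $(\Q/\Z)^k$ has $O(m^{k-1+\ve}D^{-2})$ subgroups isomorphic to $G$.

Each such subgroup has at most $\#G[q]\le qD$ elements of order $q$. The group $SL_k(\Z)$ permutes these subgroups, and it acts transitively on the $\gg q^k$ elements of order $q$ in $(\Q/\Z)^k$. So the number of subgroups containing $\xi$ is $O(m^{k-1+\ve}D^{-1}q^{1-k})$.

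The subgroup determines $L_B$, and the rows of $B$ form a basis of the dual lattice, which has covolume $m$. By Lemma \ref{bases}, each subgroup comes from $O(X^\ve(X^k/m)^{k-1})$ matrices. The contribution of our type is therefore $O(X^{k^2-k+\ve}q^{1-k}/m)$. There are $O(m^\ve)$ types of order $m$. Sum over the multiples $m$ of $q$.
\end{proof}

\section{Proof of Proposition \ref{ET}}

\subsection{Choice of the modulus}
Let $\lambda^*$ be the power of $2$ in $[X,2X)$. Summing over $\lambda=1,2,4,\dots,\lambda^*/2$, we have
\[ \psi(t)=\psi(t/\lambda^*)+\sum_\lambda\big(\psi(t/\lambda)-\psi(t/2\lambda)\big). \]
Insert this in both terms of $\phi_j$, and keep the two pieces of scale $\lambda^*$ together. Then $\phi_j$ is a sum of $O(\log X)$ functions $w((t-c)/\lambda)$. Here $1\le\lambda\le2X$, $w$ is supported in $[-3,3]$, and $w^{(i)}\ll_i1$. So it suffices to prove the proposition with $\prod_j w_j((v_j-c_j)/\lambda_j)$ in place of $\prod_j\phi_j(v_j)$.

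Fix a smooth partition of unity $1=\sum_{j=1}^n\omega_j(s)$ on $\R^n\setminus\{0\}$. We take each $\omega_j$ invariant under non-zero scalars and supported in $|s|\le2|s_j|$. Let $u=u(V)$ be the vector of cofactors. In both $N$ and $M_1$ we insert
\[ 1=\sum_{j=1}^n\omega_j(\lambda_1u_1,\dots,\lambda_nu_n). \]
After permuting the columns, it is enough to treat $j=n$. The weight vanishes if $m=0$. Otherwise it equals $\omega(z')$, where $z'_i=\lambda_iz_i/\lambda_n$ and $\omega$ is a fixed smooth function supported in $|z'|\le2$.

By \eqref{poisson}, the corresponding part of $N-M_1$ is
\[ \mathcal E=\sum_B\frac1{|m|}\sum_{0\ne\xi\in L_B}\ \sum_{y}\kappa_\xi(B^{-1}y)\,\Theta_\xi(y). \]
Here $B$ and $y$ run over the integer points of the boxes given by $\cB'$, with $m\neq0$, and
\[ \Theta_\xi(y)=\omega(z')\int w_n\Big(\frac{x\cdot z+r/m-c_n}{\lambda_n}\Big)\prod_{i=1}^kw_i\Big(\frac{x_i-c_i}{\lambda_i}\Big)e(-x\cdot\xi)\,dx . \]

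\subsection{Separation of the variables}
Substitute $x_i=c_i+\lambda_is_i$. The argument of $w_n$ becomes $s\cdot z'+\ell(y)$, with $\ell$ an affine function. Our choice of the modulus has ensured that both $s$ and $z'$ are bounded. Put
\[ F_t(s,z')=\omega(z')\,e(t\,s\cdot z')\prod_{i=1}^kw_i(s_i). \]
Integration by parts gives
\[ \widehat F_t(\sigma,\nu)\ll(1+|t|)^{4k}\prod_{i=1}^k(1+|\sigma_i|)^{-2}(1+|\nu_i|)^{-2}. \]
By Fourier inversion, $\Theta_\xi(y)$ equals, up to a factor of modulus one independent of $y$,
\[ \lambda_1\cdots\lambda_k\iint\widehat w_n(t)\,\widehat F_t\big((\lambda_i\xi_i)_i,\nu\big)\,e\big(t\ell(y)+\nu\cdot z'\big)\,d\nu\,dt . \]
The phase is affine in $y$. Consequently
\begin{equation}\label{sep}
\sum_y\kappa_\xi(B^{-1}y)\Theta_\xi(y)\ll\prod_{i=1}^k\frac{\lambda_i}{(1+\lambda_i|\xi_i|)^2}\ \sup_{\beta\in\R^k}\Big|\sum_y\kappa_\xi(B^{-1}y)e(\beta\cdot y)\Big| .
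\end{equation}

The characters of $G$ are $B^{-1}y\mapsto e(\eta\cdot y)$, where $\eta$ runs modulo $\Z^k$ over the row vectors with $\eta B\in\Z^k$. Since $|B|\le X$, these points are $1/(kX)$-separated. Expanding $\kappa_\xi$ in characters, we see that the last sum in \eqref{sep} is
\[ \ll\max_\chi|\widehat\kappa_\xi(\chi)|\sum_\eta\prod_{i=1}^k\min\big(X,\langle\eta_i+\beta_i\rangle^{-1}\big)
\ll(X\log X)^k\max_\chi|\widehat\kappa_\xi(\chi)| . \]

\subsection{Summation over the frequencies}
Apply Lemma \ref{weil} with $(D,r)\le D$. Then sum over $B$ for fixed $\xi=a/q$ by Lemma \ref{average}. This gives
\[ \mathcal E\ll X^{k^2+\ve}\sum_{q\le k!X^k}\frac{(q,r)^{1/2}}{q^{k+1/2}}\sum_{0\ne a\in\Z^k}\prod_{i=1}^k\frac{\lambda_i}{(1+\lambda_i|a_i|/q)^2}. \]
The $i$-th factor is at most $2X$ for $a_i=0$, and its sum over $a_i\ne0$ is at most $2q$. As $a\ne0$, the sum over $a$ is $O(q(X+q)^{k-1})$. Since $k\ge2$, we conclude that
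\[ \mathcal E\ll X^{k^2+\ve}\sum_{q\le k!X^k}(q,r)^{1/2}\Big(\frac{X^{k-1}}{q^{3/2}}+\frac1{q^{1/2}}\Big)\ll X^{k^2+\ve}\big(X^{k-1}+X^{k/2}\big)\ll X^{d-1+\ve}. \]
This proves Proposition \ref{ET}, and with it Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{norms}: the first bound}

\subsection{Reduction to a smooth count}
The integer matrices of determinant $r$ form $a_n(|r|)$ orbits $SL_n(\Z)A_i$. The function $A\mapsto\|AA_i\|$ is a norm, and the $\mu_0$-measure of its unit ball is $|r|^{1-n}$ times that of $\|\cdot\|$. So we may take $r=1$ from now on. After scaling, we may also assume $|A|\le\|A\|$. Implied constants may now depend on the norm, and $X$ is large.

Let $K(X)=\{\|A\|\le X\}$. Let $\varphi$ be a smooth probability density supported in $K(1)$, and put $\varphi_\lambda(A)=\lambda^{-n^2}\varphi(A/\lambda)$. Define $f_\lambda=1_{K(X)}*\varphi_\lambda$, so that
\begin{equation}\label{sandwich}
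1_{K(X-\lambda)}\le f_\lambda\le1_{K(X+\lambda)} .
\end{equation}

\begin{lemma}\label{normMT}
For $1\le l<n$ and $1\le\lambda\le X/2$,
\[ M_l(f_\lambda)=\frac{\mu_0(K(1))X^d}{\zeta(l+1)\cdots\zeta(n)}+O\big(\lambda X^{d-1}+X^{d-l/(l+1)+\ve}\big). \]
\end{lemma}
\begin{proof}
By \eqref{sandwich} it suffices to treat $M_l(1_K)$ with $K=K(X)$. Let $\eta=X^{-1/(l+1)}$. By \eqref{fibre} and \eqref{gram}, the part of $K_q$ with $P(V)\le\eta X^{n-l}$ has measure $O(X^{d+\ve}\eta^l)$. On the rest, $\|A\|=X+O(q/\eta)$, so Lemma \ref{slab}(c) bounds its measure by $O(X^{d-1}q/\eta)$. Thus $\mu_1(K_q)\ll qX^{d-l/(l+1)+\ve}$. Now use Lemmas \ref{compare} and \ref{slab}(c).
\end{proof}

By \eqref{sandwich}, applied with $X\pm\lambda$ in place of $X$, an asymptotic formula for $N(f_\lambda)$ gives one for $N(1_{K(X)})$ with an extra error $O(\lambda X^{d-1})$.

\subsection{The non-zero frequencies}
Let $T_0\asymp X^{k/(2k+1)}$ be a power of $2$. Note that $k/(2k+1)=(n-1)/(2n-1)<1/2$. By Lemma \ref{normMT} with $l=1$, the first bound follows once we show that $(N-M_1)(f_{X/T_0})\ll X^{d+\ve}/T_0$.

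Write $f_{X/T_0}$ as the sum of $f_X$ and the differences $f_{X/T}-f_{2X/T}$ for $T=2,4,\dots,T_0$. Let $f$ be one of these pieces, with $T=1$ for the first. It is supported where $\|A\|=X+O(X/T)$, and its derivatives of order $j$ are $O((T/X)^j)$.

Insert the partition $\sum_j\omega_j(u)$, and again consider only $j=n$. Put $F_B(x,z)=\omega(z)f(A)$, with $A$ as in \eqref{chart}. Apply \eqref{poisson}, and then Poisson summation in $z$ on each coset of $\Z^k$ in $L_B$. The resulting part of $N-M_1$ satisfies
\[ |\mathcal E|\le\sum_B\sum_{0\ne\xi\in L_B}\sum_{\nu\in\Z^k}|\widehat F_B(\xi,\nu)|\max_\chi|\widehat\kappa_\xi(\chi)| . \]
By integration by parts, we may restrict to $|\xi|\le X^{\ve-1}T$ and $|\nu|\le X^\ve T$ with negligible error.

The dual of $L_B$ has covolume $|m|$, and it has $O(X^k/|m|)$ points in any ball of radius $O(X)$. So Parseval's identity for the periodization of $F_B$ gives $\sum_{\xi,\nu}|\widehat F_B(\xi,\nu)|^2\ll X^k\int|F_B|^2$.

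For fixed $|z|\le2$, the norm of the matrix \eqref{chart} with $r=0$ is a norm in $(B,x)\in\R^d$, uniformly equivalent to $|(B,x)|$. On the support of $F_B$ it equals $X+O(X/T)$. Hence $\sum_B\int|F_B|^2\ll X^d/T$.

There are $O(X^\ve(qT/X)^k)$ non-zero $\xi$ of denominator $q$ in our range. Lemma \ref{weil} with $r=\pm1$ and Lemma \ref{average} therefore give
\[ \sum_B\sum_{\xi\neq0}\sum_\nu\max_\chi|\widehat\kappa_\xi(\chi)|^2\ll X^\ve T^k\sum_{q\ll X^k}\frac1q\Big(\frac{qT}X\Big)^k\frac{X^{k^2}}{q^k}\ll X^{k^2-k+\ve}T^{2k}. \]
By the Cauchy--Schwarz inequality, $\mathcal E\ll X^{d-k/2+\ve}T^{k-1/2}\ll X^{d+\ve}/T_0$, as required. \qed

\section{Proof of Theorem \ref{norms}: the second bound}

Let $n=k+l$ with $l\ge9$ and $n\ge C_0l^3$, where $C_0$ is a large absolute constant. In exponents, $O(l^2)$ always has an absolute implied constant. Put
\[ H=X^{4/l},\qquad f=f_{H^2},\qquad f_V(W)=f(V;W). \]

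\begin{proposition}\label{large}
We have $N(f)=\fS_l(1)M_l(f)+O(X^{d-1+\ve})$.
\end{proposition}

Together with Lemma \ref{normMT}, this gives the saving $1-8/l$. Take $l=\lfloor(n/C_0)^{1/3}\rfloor$. If this is less than $9$, the second bound is vacuous once $C$ is large. So Proposition \ref{large} completes the proof of Theorem \ref{norms}.

\subsection{The orthogonal lattice}
Only primitive $V$ occur in $N(f)$ and $M_l(f)$. Denote their contributions by $N_V$ and $I_V$. By Lemma \ref{upper}(b) and \eqref{fibre},
\begin{equation}\label{trivial}
N_V+I_V\ll X^{(l-1)n+\ve}X^k/P(V).
\end{equation}

Let $U=U(V)$ be an $l\times n$ matrix whose rows $u_1,\dots,u_l$ form a reduced basis of the integer vectors orthogonal to the rows of $V$, with $|u_1|\le\dots\le|u_l|$. Then $U$ is primitive. The map $w\mapsto wU^T$ identifies the quotient of $\Z^n$ by the row lattice of $V$ with $\Z^l$. Changing the sign of $u_1$ if necessary, we therefore have
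\[ \det(V;W)=\det(WU^T)\qquad\text{for all real }W . \]

The \emph{type} of $V$ is the tuple of powers of two $Y_j$ with $Y_j/2<|u_j|\le Y_j$. There are $O(X^\ve)$ types, and we fix one. Put $\Pi=Y_1\cdots Y_l\asymp P(V)\ll X^k$. Let $\cU$ be the set of all integer $l\times n$ matrices whose rows satisfy $|u_j|\le2Y_j$, and let $\E$ denote the average over $\cU$.

We have $\#\cU\asymp\Pi^n$. By Lemma \ref{bases}, each orthogonal lattice arises from $O(X^\ve(X^k/\Pi)^{k-1})$ matrices $V$. So for any function $\Theta\ge0$ on $\cU$,
\begin{equation}\label{major}
\sum_{V\text{ of the given type}}\frac{X^k}{P(V)}\,\Theta(U(V))\ll X^{kn+\ve}\Big(\frac{\Pi}{X^k}\Big)^l\,\E\,\Theta(U).
\end{equation}

By \eqref{trivial}, a type with $\Pi<X^{k-1}$ thus contributes $O(X^{d-1+\ve})$. The same holds if $Y_l>XY_1$. In that case each lattice has at least $X$ bases in $\cU$, obtained by adding multiples of $u_1$ to $u_l$, so \eqref{major} with $\Theta=1$ improves by a factor $X$. We may therefore assume that
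\begin{equation}\label{good}
X^{k-1}\le\Pi\ll X^k,\qquad Y_l\le XY_1\ll X^{n/l}.
\end{equation}

\subsection{The principal frequencies}
Put
\[ Y=X^{n/l+2},\qquad \Gamma=\{Z\in SL_l(\Z):|Z|\le Y\},\qquad \Sigma(\theta)=\sum_{Z\in\Gamma}e(\theta\cdot Z). \]
By \eqref{good}, $|WU^T|<Y$ on the support of $f_V$. Since $\theta\cdot WU^T=\theta U\cdot W$, orthogonality gives
\[ N_V=\int_{(\R/\Z)^{l\times l}}\Sigma(\theta)F(\theta U)\,d\theta,\qquad F(\Xi)=\sum_Wf_V(W)e(-\Xi\cdot W)=\sum_{\Xi'\equiv\Xi\bmod1}\widehat{f_V}(\Xi'). \]
We have $\widehat{f_V}(\Xi)\ll_jX^{ln}(H^2|\Xi|)^{-j}$ for every $j$. So frequencies with $|\Xi'|>1/H$ are negligible.

Call $\theta$ \emph{principal} if it has a real representative with $|\theta U|\le1/H$. Such a representative is unique. Let $\cA_U$ be the set of $\theta$ that satisfy $\langle\theta U\rangle\le1/H$ but are not principal.

Let $\Phi$ be the density of the push-forward of $f_V(W)\,dW$ under $W\mapsto WU^T$. Then $\widehat\Phi(\theta)=\widehat{f_V}(\theta U)$. We extend the integral over the principal $\theta$ to all of $\R^{l\times l}$ and apply Fourier inversion. This gives
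\begin{equation}\label{split}
N_V=\sum_{Z\in\Gamma}\Phi(Z)+\int_{\cA_U}\Sigma(\theta)F(\theta U)\,d\theta+O(1).
\end{equation}

Let $\partial=\prod_{i,j}\partial/\partial Z_{ij}$. Let $u_j^*$ be the basis dual to $u_j$ in the row space of $U$. As the basis is reduced, $|u_j^*|\ll1/Y_j$. Differentiating $\Phi$ in $Z_{ij}$ corresponds to differentiating $f_V$ in its $i$-th row along $u_j^*$. Hence
\[ \int|\partial\Phi|\ll X^{ln}\Pi^{-l}\le X^{l^2+l}. \]
Write $\Phi(Z)=\pm\int_{Z'\ge Z}\partial\Phi(Z')\,dZ'$, with the inequality taken entrywise. Apply Theorem \ref{main} in dimension $l$ to the boxes $\{-Y\le Z\le Z'\}$. Since $\int\Phi\,d\mu_1=I_V$, we get
\begin{equation}\label{principal}
\sum_{Z\in\Gamma}\Phi(Z)-\fS_l(1)I_V\ll X^{l^2+l}Y^{l^2-l-1+\ve}\ll X^{(l-1)n-n/l+O(l^2)} .
\end{equation}

\subsection{The remaining frequencies}

\begin{lemma}\label{hash}
Under \eqref{good},
\[ \E\ 1_{U\text{ primitive}}\int_{\cA_U}|\Sigma(\theta)|^2d\theta\ll X^{(l-2)n+O(l^2)}H^{-n/2}. \]
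\end{lemma}
\begin{proof}
The entries of a random $U\in\cU$ are independent, and its columns $U_c$ are identically distributed. A multiple of the Fej\'er kernel gives a function
\[ \mathcal K(t)=\sum_{|h|\le H/4}\alpha_he(ht)\ge1_{\langle t\rangle\le1/H},\qquad 0\le\alpha_h\ll1/H . \]

\emph{Step 1: each column gains a factor $H$.} Call a row $\theta_i$ of $\theta$ \emph{major} if there is an integer $1\le h\le H/4$ with $\langle h\theta_{ij}\rangle\le1/(8lY_j)$ for all $j$. In that case $\theta_i=a/h+\theta_i'$ with $a\in\Z^l$, and $|\theta_i'U|\le1/(4h)$ for all $U\in\cU$.

Suppose in addition that $U$ is primitive and $\langle\theta_iU\rangle\le1/H$. Then $\langle aU/h\rangle\le1/(2h)$, so $aU\equiv0\pmod h$. Primitivity gives $a\equiv0\pmod h$. Thus $\theta_i'$ represents $\theta_i$, and $|\theta_i'U|=\langle\theta_iU\rangle\le1/H$. Consequently, if $\theta\in\cA_U$ for some primitive $U\in\cU$, then some row $\theta_i$ is not major.

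For such a row we claim that $\E\,\mathcal K(\theta_i\cdot U_c)\ll1/H$. Take a Schwartz function $w\ge1_{[-2,2]}$ with $\widehat w$ supported in $[-1/(8l),1/(8l)]$. The law of $U_c$ is bounded by a constant times $\prod_jY_j^{-1}w(U_{jc}/Y_j)$. With this weight, Poisson summation shows that every term $h\ne0$ of $\mathcal K$ contributes zero. This proves the claim.

Let $n_1=\lfloor n/2\rfloor$, and let $U'$ consist of the first $n_1$ columns of $U$. Apply the claim to the other columns. For every $\theta$ we obtain
\[ \E\ 1_{U\text{ primitive}}1_{\theta\in\cA_U}\ll H^{-n/2}\ \E\prod_{i\le l}\prod_{c\le n_1}\mathcal K(\theta_i\cdot U_c). \]
Multiply by $|\Sigma(\theta)|^2$, expand, and integrate over the whole torus. The left side of the lemma is
\begin{equation}\label{pairs}
\ll H^{-n/2}H^{-ln_1}\sum_{\substack{Q\in\Z^{l\times n_1}\\|Q|\le H}}\E\ \#\{(Z,Z')\in\Gamma^2:Z'-Z=QU'^T\}.
\end{equation}

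\emph{Step 2: counting pairs.} Consider the matrices $Q$ of rank $s$. Choosing $s$ independent columns first, we see that there are $O(H^{s(l+n_1)})$ of them. For each one, $QU'^T$ takes any given value with probability $O(\Pi^{-s})$, and its columns lie in the column space of $Q$.

Fix $Z\in\Gamma$ and $Q$. We claim that the number of $Z'\in\Gamma$ for which $Z'-Z$ has its columns in that space is
\begin{equation}\label{completions}
\ll(H^lY)^{s(l-1)+\ve}\ll X^{s(l-1)n/l+O(l^2)}.
\end{equation}
This is trivial for $s=0$, and it follows from Lemma \ref{bases} for $s=l$. Let $0<s<l$. By Cramer's rule there is a non-singular $R\in M_l(\Z)$ with $|R|\ll H^l$ whose first $l-s$ rows annihilate $Q$. Then $RZ'$ has determinant $\det R$, its entries are $O(H^lY)$, and its first $l-s$ rows are those of $RZ$. So \eqref{completions} follows from Lemma \ref{upper}(b), since $g\le P$.

By Lemma \ref{bases}, $\#\Gamma\ll X^{(l-1)n+O(l^2)}$. By \eqref{good}, $\Pi^{-s}\le X^{-sn+O(l^2)}$. The matrices of rank $s$ therefore contribute to \eqref{pairs} at most
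\[ H^{-n/2}X^{(l-2)n+O(l^2)}\big(X^{n/l}H^{-n_1}\big)^{l-s}. \]
The last factor is at most $1$, because $n_1\ge n/4$.
\end{proof}

\subsection{Proof of Proposition \ref{large}}
Each fibre of $W\mapsto WU^T$ contains $O((X^k/\Pi)^l)$ integer points with $|W|\ll X$. By Parseval's identity and \eqref{good},
\[ \int|F(\theta U)|^2d\theta=\sum_Z\Big|\sum_{WU^T=Z}f_V(W)\Big|^2\ll X^{ln+l}. \]
So the integral in \eqref{split} is $O(\Theta(U))$, where
\[ \Theta(U)=1_{U\text{ primitive}}\Big(X^{ln+l}\int_{\cA_U}|\Sigma(\theta)|^2d\theta\Big)^{1/2}. \]
This bound depends on $V$ only through $U$. By Lemma \ref{hash} and the Cauchy--Schwarz inequality,
\[ \E\,\Theta(U)\ll X^{(l-1)n+O(l^2)}H^{-n/4}=X^{(l-1)n-n/l+O(l^2)}. \]
Combining this with \eqref{major}, \eqref{split} and \eqref{principal}, we obtain
\[ \sum_{V\text{ of the given type}}|N_V-\fS_l(1)I_V|\ll X^{d-n/l+O(l^2)} . \]
Since $n/l\ge C_0l^2$, this is $O(X^{d-1})$ if $C_0$ is large enough. Summing over the types proves Proposition \ref{large}, and hence Theorem \ref{norms}. \qed

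\end{document}
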